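\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{notation*}{Notation}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\hS}{\hat S}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{On finitary isomorphism for the $T,T^{-1}$ process with drift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when the one-dimensional $T,T^{-1}$ process with drift is finitarily isomorphic to an i.i.d.\ process. If the walk steps to the right with probability $p>1/2$ and the scenery has $k$ equally likely colors, this happens exactly when $p>k/(k+1)$. M.~Keane and J.~Steif \cite{KeSt} found, for every $p>1/2$, an isomorphism from an i.i.d.\ process which is finitary in one direction. With two colors, one which is finitary in both directions therefore exists if and only if $p>2/3$. The necessity of the condition comes from U.~Gabor's idea \cite{Ga} of testing a finitary code on repetitions of a typical word. Its sufficiency comes from a new criterion for finitary isomorphism, which needs no renewal state.
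\end{abstract}

\section{Introduction}

A process is a stationary sequence $X=(X_n)_{n\in\Z}$ of random variables with a finite or countable alphabet. A factor map from $X$ to a process $Y$ is a shift-equivariant measurable map $\phi$ which carries the law of $X$ to that of $Y$. It is an isomorphism if it is almost everywhere invertible. It is finitary if, almost surely, some finite window $X_{-r},\dots,X_r$ determines $\phi(X)_0$; the least such $r$ is the coding radius. Two processes are finitarily isomorphic if there is an isomorphism between them such that both it and its inverse are finitary.

Fix $1/2<p<1$, $q=1-p$ and an integer $k\ge2$. Let $(X_n)_{n\in\Z}$ be independent steps, equal to $1$ with probability $p$ and to $-1$ with probability $q$. Put $S_0=0$ and $S_{n+1}-S_n=X_n$. Independently, give each level $x\in\Z$ a color $C_x$, the colors being independent and uniform in $\{1,\dots,k\}$. The $T,T^{-1}$ process with drift is
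\[
Z_n=(X_n,C_{S_n}).
\]
It is ergodic. The walk visits $(p-q)n+o(n)$ levels in $n$ steps, so
\[
h(Z)=H(p,q)+(p-q)\log k .
\]

For the symmetric walk, Kalikow \cite{Ka82} proved that the process is not Bernoulli. With a drift it is Bernoulli (see den Hollander and Steif \cite{HS}), and one can ask whether the isomorphism may be taken finitary, as Keane and Smorodinsky showed it may for i.i.d.\ processes and mixing Markov chains \cite{KS1,KS2}. Steif \cite{St01} showed that the process of a symmetric simple walk is not a finitary factor of an i.i.d.\ process in any dimension. Keane and Steif \cite{KeSt} then showed that with a drift there is an isomorphism from an i.i.d.\ process onto $Z$ which is finitary in that direction.

This leaves the problem of whether $Z$ is finitarily isomorphic to an i.i.d.\ process. A positive answer for all $p$ would have followed from the conjecture of Rudolph and Smorodinsky \cite{Ru81,Sm} that every finitary factor of an i.i.d.\ process is finitarily isomorphic to one. Gabor \cite{Ga} refuted that conjecture with a specially built process. The positive results of Rudolph \cite{Ru82} and Spinka \cite{Sp} need a renewal state, and the natural renewal times of $Z$ are of no use here: no finite window shows that the walk will never come back. As far as we know, the problem has not been decided for any value of $p$. Its answer turns out to depend on $p$:

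\begin{thm}\label{thm:main}
The process $Z$ is finitarily isomorphic to an i.i.d.\ process if and only if $p>k/(k+1)$.
\end{thm}

The threshold has a simple meaning. Going back over $m$ levels costs the walk a factor $(q/p)^m$. In return it sees again $m$ colors, which would otherwise have cost $k^{-m}$. Accordingly, put
\[
h_*=H(p,q)+(p-q)\log\frac pq=p\log\frac1q+q\log\frac1p,
\]
so that $h(Z)<h_*$ if and only if $p>kq$, that is, $p>k/(k+1)$. Theorem \ref{thm:main} is the combination of the next two statements.

\begin{thm}\label{thm:neg}
Every i.i.d.\ finitary factor of $Z$ has entropy at most $h_*$. If $Z$ is finitarily isomorphic to an i.i.d.\ process, then $h(Z)<h_*$.
\end{thm}

\begin{thm}\label{thm:pos}
If $p>kq$, then $Z$ is finitarily isomorphic to an i.i.d.\ process.
\end{thm}

The bound $h_*$ does not depend on the scenery. In particular, for $p<kq$ the finitary forms of Sinai's factor theorem and of the weak Pinsker property both fail for $Z$.

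Theorem \ref{thm:neg} rests on the main observation of \cite{Ga}: a process with a finitary i.i.d.\ factor cannot repeat a typical word too cheaply. There the repetitions are adjacent and are planted by hand. Here they are separated by atypical stretches, in which the walk goes back, and the process supplies them by itself. Theorem \ref{thm:pos} says that for $Z$ there is no other obstruction. Its proof uses the relative isomorphism theorem of Meyerovitch and Spinka \cite{MS}, and the decomposition of a conditional law into finite-range kernels due to Kalikow \cite{Ka90} and to Comets, Fern\'andez and Ferrari \cite{CFF}.

\begin{notation*}
Logarithms are natural, intervals are intervals of integers, and $Z_m^n=(Z_m,\dots,Z_n)$. We write $(E,X)$ for jointly stationary processes and $E\times X$ for independent ones. The symbol $\cong$ denotes finitary isomorphism, and $\cong_E$ denotes a finitary isomorphism which fixes the component $E$. An i.i.d.\ process of entropy $s$ is denoted by $B(s)$. A function of a process is finitary if it is almost surely determined by a finite window. It is almost continuous if its restriction to some set of full measure is continuous.
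\end{notation*}

\section{Proof of Theorem \ref{thm:neg}}

Let $\phi$ be a finitary factor map from $Z$ onto an i.i.d.\ process $Y$ of entropy $h'$, and let $R_i$ be its coding radius at $i$. For a word $w=Z_0^{n-1}$, let $[\phi(w)]$ be the cylinder of $Y$ which fixes the symbols $Y_i$ with $[i-R_i,i+R_i]\subset[0,n)$. This cylinder depends only on $w$. The following estimate is the one behind \cite[Lemma 2.1]{Ga}.

\begin{lem}\label{lem:gabor}
Almost surely, $\liminf_n-\frac1n\log\Prob([\phi(Z_0^{n-1})])\ge h'$.
\end{lem}

\begin{proof}
Let $\pi$ be the law of $Y_0$. For every $M$,
\[
-\log\Prob([\phi(Z_0^{n-1})])\ge\sum_{M\le i<n-M}\mathbf 1\{R_i\le M\}\log\frac1{\pi(Y_i)} .
\]
By the ergodic theorem, the lower limit is at least $\Ex[-\log\pi(Y_0);R_0\le M]$, which increases to $h'$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:neg}}: Fix a typical realization of $Z$, and let $w$ be its word on $[0,n)$. Let $d=(p-q)n+o(n)$ be the sum of the steps of $w$, and let $\alpha(w)=e^{-nH(p,q)+o(n)}$ be the probability of this sequence of steps. By Stirling's formula $\Prob(S_n=d)=e^{-o(n)}$, and $\Prob(S_n=-d)=(q/p)^d\,\Prob(S_n=d)$. Hence
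\begin{equation}\label{eq:cost}
\alpha(w)\,\Prob(S_n=-d)=e^{-nh_*+o(n)} .
\end{equation}

Let $F_r$ be the event that $w$ occurs at each of the times $0,2n,\dots,2rn$, and that the steps in each of the $r$ intervals between these occurrences sum to $-d$. On $F_r$ all the occurrences start at level $0$, so their colors have to be paid for only once:
\[
\Prob(F_r)=\Prob(Z_0^{n-1}=w)\,\bigl(\alpha(w)\,\Prob(S_n=-d)\bigr)^r .
\]
On the other hand, $F_r$ forces $Y$ into $r+1$ translates of $[\phi(w)]$, which involve disjoint sets of coordinates. Thus $\Prob(F_r)\le\Prob([\phi(w)])^{r+1}$. Letting $r\to\infty$ gives $\alpha(w)\Prob(S_n=-d)\le\Prob([\phi(w)])$. By \eqref{eq:cost} and Lemma \ref{lem:gabor}, $h'\le h_*$.

Suppose now that $\phi$ has a finitary inverse, so that $h'=h(Z)$. We gain a further exponential factor from the intervals between the occurrences, by the argument of \cite{MSh,St26}. Let $f_i=X_i$ if the coding radius of $\phi^{-1}$ at $i$ is at most $M$, and $f_i=-1$ otherwise. Then $f_i\le X_i$, and $f_i$ is a function of $Y_{i-M}^{i+M}$. Fix $M$ with $\Ex f_0>0$. The event
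\[
G=\Bigl\{\sum_{n+M\le i<2n-M}f_i\le2M\Bigr\}
\]
depends only on $Y_n^{2n-1}$. By Hoeffding's inequality, applied along the residue classes modulo $2M+1$, there is $c>0$ with $\Prob(G)\le e^{-cn}$ for all large $n$. Since $d>0$ for large $n$, the event $F_r$ forces a translate of $G$ in each of the $r$ intermediate intervals. Therefore
\[
\Prob(F_r)\le\Prob([\phi(w)])^{r+1}e^{-cnr},
\]
and as before $h(Z)+c\le h_*$.\hfill$\square$

\section{Proof of Theorem \ref{thm:pos}}

We first prove a general criterion, Proposition \ref{prop:crit}. We then cut the walk into long blocks and apply the criterion to them. The blocks are exposed in an unusual order: a block in which the walk may go back is exposed only after the blocks on both sides of it whose colors it would force to agree.

Say that a process $X$ is \emph{layered} over $E$ if there are finitary factors $X^{(1)},X^{(2)},\dots$ of $(E,X)$ with the following properties. Each $X^{(n)}$ shows the symbols of $X$ on a set of sites and is blank elsewhere, and these sets increase to $\Z$. Given $(E,X^{(1)},\dots,X^{(n-1)})$, the symbols of $X^{(n)}$ are independent, and their laws are finitary functions of the conditioning. For example, $X$ is layered over $E$ if its symbols are independent given $E$, with laws that are finitary functions of $E$. Layered processes are a special case of the finitarily pro-dependent processes of \cite{MS}, and Section 3 of that paper gives the following.

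\begin{thm}[Meyerovitch and Spinka]\label{thm:MS}
Two countable-valued i.i.d.\ processes of equal entropy are finitarily isomorphic. If $E$ is ergodic and aperiodic and $X$ is layered over $E$, then $(E,X)\cong_E E\times B(h(X\mid E))$.
\end{thm}

We need a version for conditional laws which are only almost continuous. It comes from an infinite cancellation in the manner of Eilenberg's swindle, at the price of a small i.i.d.\ factor.

\begin{lem}\label{lem:swindle}
Let $E$ be ergodic and aperiodic. Let $L$ be an $\N$-valued process with $H(L_0)<\infty$ whose symbols are independent given $E$. Suppose that $\pi(n)=\Prob(L_0=n\mid E)$ is almost continuous for every $n$. Then for every $s>0$,
\[
(E,L)\times B(s)\cong_E E\times B(s+h(L\mid E)).
\]
\end{lem}

\begin{proof}
Call such an $L$ a continuous extension of $E$. We first find a continuous extension $L'$ of $(E,L)$, with $H(L'_0)$ as small as we wish, such that $(L,L')$ is layered over $E$.

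Let $\Omega$ be a set of full measure on which every $\pi(n)$ is continuous. Given radii $r_1<r_2<\cdots$, let $\sigma_j(n)$ be the infimum of $\pi(n)$ over the points of $\Omega$ which agree with $E$ on $[-r_j,r_j]$, and let $\sigma_0=0$. Then $\sigma_j(n)\uparrow\pi(n)$ almost surely. Given $(E,L)$, choose the symbols of $L'$ independently and equivariantly, with
\[
\Prob(L'_0=j\mid E,L)=\frac{\sigma_j(L_0)-\sigma_{j-1}(L_0)}{\pi(L_0)} .
\]
This is almost continuous. We have $\Prob(L'_0>j)=1-\Ex\sum_n\sigma_j(n)$, so $H(L'_0)$ is small if the radii are large enough. Let the $j$-th layer show $(L_t,L'_t)$ wherever $L'_t\le j$. Given $E$ and the earlier layers, the sites are independent. If the origin has not been shown yet, it takes the value $(n,j)$ with probability $(\sigma_j(n)-\sigma_{j-1}(n))/(1-\sum_m\sigma_{j-1}(m))$, which is finitary. So $(L,L')$ is layered over $E$.

Repeat this construction, starting from $E_0=E$ and $E_1=(E,L)$. We obtain processes $E_{j+1}=(E_j,L^{j+1})$ with $\sum_{j\ge2}H(L^j_0)<s$, such that $E_{j+2}\cong_{E_j}E_j\times B_j$ for i.i.d.\ processes $B_j$. Here Theorem \ref{thm:MS} applies at each step, because $E_{j+1}$ is a factor of $E_j\times B_j$ and hence is ergodic.

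Give countable products of processes the product topology, and write $\approx$ for an isomorphism which is a homeomorphism between sets of full measure. For processes with countable alphabets, $\approx$ is the same as $\cong$. Composing the even steps and the odd steps separately gives
\begin{equation}\label{eq:swindle}
E_0\times B_0\times B_2\times\cdots\;\approx\;(E,L,L^2,L^3,\dots)\;\approx\;E_1\times B_1\times B_3\times\cdots ,
\end{equation}
and all the maps fix $E$.

Next, $\prod_{i\ge1}B(h_i)\approx B(\sum_ih_i)$ whenever the $h_i$ are positive and summable. To see this, take an i.i.d.\ process $\Gamma$ whose symbols consist of an index $i\ge1$ and a label. Let its $i$-th layer show the symbols of index at most $i$. Choose successively the probability of index $i$ given index at least $i$, close to $1$, and then the law of the label given index $i$, so that the $i$-th layer has entropy exactly $h_i$ given the earlier ones. By Theorem \ref{thm:MS} the $i$-th layer can be exchanged for $B(h_i)$, relative to the earlier ones. Since $\Gamma_0$ is shown in some layer, $\prod_iB(h_i)\approx\Gamma\cong B(\sum_ih_i)$.

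Thus \eqref{eq:swindle} gives $E\times B(s'')\cong_E(E,L)\times B(s')$, with $s'\le\sum_{j\ge2}H(L_0^j)<s$. Comparing entropies relative to $E$ shows that $s''=s'+h(L\mid E)$. Now multiply both sides by $B(s-s')$.
\end{proof}

From now on let $\epsilon_n=2^{-n}/10$ for $n\ge0$, and $\epsilon_{-1}=1$. The numbers $\theta_n=\epsilon_{n-1}-\epsilon_n$ form a probability vector $\theta$ with $H(\theta)<1$.

\begin{prop}\label{prop:crit}
Let $(E,\xi)$ be jointly stationary, with $E$ ergodic and aperiodic. Let $\prec$ be a total order on $\Z$ which is an equivariant measurable function of $E$, and let $\mu_t$ be the law of $\xi_t$ given $E$ and $(\xi_u)_{u\prec t}$. Suppose we are given, equivariantly, finite sets $A_t(0)\subset A_t(1)\subset\cdots\subset\{u:u\prec t\}$ which are finitary functions of $E$, and probability vectors $\mu_{t,n}$ determined by $\xi|_{A_t(n)}$ and a finitary function of $E$. Assume that:
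\begin{enumerate}
\item $\mu_t\ge(1-\epsilon_n)\mu_{t,n}$ almost surely, for all $n\ge0$.
\item Let $L$ be i.i.d.\ with law $\theta$ and independent of $E$, and draw arrows from each $t$ to the points of $A_t(L_t)$. Then almost surely only finitely many sites can be reached from $0$.
\end{enumerate}
Then $(E,\xi)\times B(1)\cong_EE\times B(s)$ for some $s$.
\end{prop}

\begin{proof}
The vector $\bar\sigma_n=\max_{j\le n}(1-\epsilon_j)\mu_{t,j}$ is at most $\mu_t$ and has mass at least $1-\epsilon_n$. Put $\sigma_{-1}=0$, and let $\sigma_n$ be the convex combination of $\sigma_{n-1}$ and $\bar\sigma_n$ which has mass $1-\epsilon_n$. Then $\sigma_n\uparrow\mu_t$, so
\[
\mu_t=\sum_{n\ge0}\theta_n\kappa_{t,n},\qquad \kappa_{t,n}=(\sigma_n-\sigma_{n-1})/\theta_n .
\]
Each $\kappa_{t,n}$ is a probability vector determined by $\xi|_{A_t(n)}$ and a finitary function of $E$. In particular $\mu_t$ is a uniform limit of finitary functions, so it is almost continuous.

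Given $(E,\xi)$, choose the $L_t$ independently, with $L_t=n$ having probability $\theta_n\kappa_{t,n}(\xi_t)/\mu_t(\xi_t)$. Given $E$ and $(\xi_u,L_u)_{u\prec t}$, the pair $(L_t,\xi_t)$ then equals $(n,\omega)$ with probability $\theta_n\kappa_{t,n}(\omega)$. It follows that $L$ is i.i.d.\ with law $\theta$ and independent of $E$. It also follows that, given $E$, the variables $(L_u)_{u\succ t}$ are independent of $(\xi_u,L_u)_{u\preceq t}$. Hence the law of $\xi_t$ given $E$, $L$ and $(\xi_u)_{u\prec t}$ is $\kappa_{t,L_t}$. By the chain rule, if a finite set $K$ is closed under the arrows, then the law of $\xi|_K$ given $(E,L)$ is $\prod_{t\in K}\kappa_{t,L_t}(\xi_t)$.

Let the depth of $t$ be the length of the longest path of arrows from $t$. By (ii) it is finite, and it is a finitary function of $(E,L)$. By the product formula, the symbols of depth $n$ are independent given $(E,L)$ and the symbols of smaller depth, with laws $\kappa_{t,L_t}$. So $\xi$ is layered over $(E,L)$, and $(E,L,\xi)$ is isomorphic, in the sense of $\cong_E$, to the product of $E$ and an i.i.d.\ process. In particular $(E,\xi)$ is ergodic.

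Finally, $L$ is a continuous extension of $(E,\xi)$, and $h(L\mid E,\xi)\le H(\theta)<1$. By Lemma \ref{lem:swindle},
\[
(E,\xi)\times B(1)\cong_E(E,\xi,L)\times B(1-h(L\mid E,\xi)),
\]
which completes the proof.
\end{proof}

We now return to the walk and assume that $p>kq$. For a large integer $N$, cut time into \emph{blocks}, indexed by $t\in\Z$, whose lengths $\ell_t$ are independent, uniform in $\{N,N+1\}$ and independent of $Z$. Let $D_t$ be the sum of the steps in block $t$, and let $\hS_t$ be the level at which the block starts. Say that block $t$ \emph{climbs} the level $x$ if $\hS_t\le x<\hS_{t+1}$, and that it \emph{descends} $x$ if $\hS_{t+1}\le x<\hS_t$. The \emph{letter} $V_t$ consists of $D_t$ and the list of the colors of the levels which $t$ climbs. Then $(\ell,V)$ is a process indexed by the blocks.

\begin{prop}\label{prop:block}
For all large $N$, $(\ell,V)\times B(2)\cong_\ell\ell\times B(s)$ for some $s$.
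\end{prop}

Before proving this, we show that $Z$ can itself supply the block structure and the extra i.i.d.\ factor.

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:pos}}: Consider the two words of steps
\[
w=({+}{+}{-}{+}{-}{-}),\qquad w'=({+}{+}{-}{-}{+}{-}).
\]
They have the same probability and the same sum. In both, ${+}{+}$ occurs only at the beginning and the last step is $-$, so no two occurrences of these words overlap. Replace every occurrence of $w'$ by $w$, and read the same scenery along the new walk. This gives a finitary factor $\bar Z$ of $Z$. Given $\bar Z$, the original choices between $w$ and $w'$ are independent fair bits. Since both walks visit every level, $Z$ is recovered finitarily from $\bar Z$ and these bits. By Theorem \ref{thm:MS},
\[
Z\cong\bar Z\times B(s_0),\qquad s_0=2p^3q^3\log2 .
\]

Let $W$ be the stationary process which marks the first time of each block. It is finitarily isomorphic to a mixing finite Markov chain, so $W\cong B(h(W))$ by \cite{KS2}. Moreover $h(W)\le(\log2)/N$.

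Let $Z'$ be obtained from $Z$ by making only those replacements which lie within a single block. Then $(W,Z')$ is $W\times\bar Z$ together with the fair bits at the occurrences which straddle a boundary between blocks. Thus $(W,Z')\cong W\times\bar Z\times B(s_1)$, with $s_1\le(\log2)/N$.

Write each letter $V_t$ at the first time of its block. Then $(W,V)$ is a finitary factor of $(W,Z')$. Given $(W,V)$, the words of steps of $Z'$ in the different blocks are independent, with laws depending only on $(\ell_t,D_t)$. Together with $(W,V)$ these words determine $Z'$ finitarily, since every level is climbed by some block. Thus $(W,Z')\cong(W,V)\times B(s_2)$ for some $s_2\ge0$. For large $N$ we obtain
\[
Z\cong W\times\bar Z\times B(s_0-h(W))\cong(W,Z')\times B(s_0-h(W)-s_1)\cong(W,V)\times B(s_3),
\]
where $s_3\ge s_0/2$.

By Theorem \ref{thm:MS}, applied over $W$, we may replace $B(s_3)$ by independent labels, one for each block, of entropy $(N+\frac12)s_3$. This is at least $2$ for large $N$. The resulting process is the tower with height function $\ell$ over $(\ell,V)\times B((N+\frac12)s_3)$. A finitary isomorphism which fixes $\ell$ lifts to the towers. So, by Proposition \ref{prop:block}, $Z$ is finitarily isomorphic to $W$ with i.i.d.\ labels on its blocks. By Theorem \ref{thm:MS} again, this is finitarily isomorphic to the product of $W$ and an i.i.d.\ process, and hence to an i.i.d.\ process.\hfill$\square$

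\medskip
It remains to prove Proposition \ref{prop:block}. From here on, all intervals are intervals of blocks.

\paragraph{Marks.}
Fix an integer $\lambda>1/(p-q)$, and put $\delta=1/(2\lambda+2)$ and $g=(N+1)/\lambda$. Call the block $t$ \emph{bad} if $D_t<g$, and \emph{good} otherwise. The hypothesis $p>kq$ is used only through the inequality
\[
\Ex k^{-X_0}=1+(k-1)(kq-p)/k<1 .
\]
Together with the law of large numbers, it gives
\[
\gamma:=\delta^{-1}\max_{n\in\{N,N+1\}}\bigl(\Prob(S_n<g)+\Ex k^{-S_n}\bigr)\longrightarrow0\qquad(N\to\infty).
\]
Take $N$ so large that $\beta:=2\gamma^{1/(4\lambda+4)}\le1/100$.

Mark every bad block. Mark each good block independently, with the probability, depending on its length, which makes the total probability of a mark equal to $\delta$ for both lengths. Let $M_t$ be the indicator of a mark, and let $E=(\ell,M)$. Then $M$ is i.i.d.\ and independent of $\ell$. Also $M$ is layered over $(\ell,V)$, with relative entropy less than $1$. It therefore suffices to prove that
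\begin{equation}\label{eq:goal}
(E,V)\times B(1)\cong_EE\times B(s)\quad\text{for some }s .
\end{equation}

We condition on $E$ throughout. The $D_t$ are then independent, and independent of the scenery. Let $\nu_t$ be the law of the single letter $V_t$, and let $\nu=\prod_t\nu_t$. Unmarked blocks are good, and for every $t$,
\begin{equation}\label{eq:small}
\int_{\{t\text{ is bad}\}}k^{\max(-D_t,0)}\,d\nu_t\le\gamma .
\end{equation}

\paragraph{Windows and the order.}
For a set $\Phi$ of blocks, the $\Phi$-\emph{score} of an interval is the number of its blocks outside $\Phi$ minus $\lambda$ times the number of its blocks in $\Phi$. Since always $D_t\ge-\lambda g$,
\begin{equation}\label{eq:score}
\hS_{e+1}-\hS_m\ge g\cdot(\Phi\text{-score of }[m,e])\quad\text{if $\Phi$ contains all bad blocks of }[m,e].
\end{equation}
The $M$-score is the score for the set of marked blocks. Its mean is $1/2$ per block.

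Call an interval \emph{closed} if all its initial and final segments have nonnegative $M$-score. Call $c\in\Z$ a \emph{cut} if all intervals ending at $c-1$ and all intervals starting at $c$ have nonnegative $M$-score. The origin is a cut with positive probability, so cuts have positive density in both directions. If $c<c'$ are cuts, then $[c,c')$ is closed.

A nonempty intersection of closed intervals is closed. Hence every block $u$ lies in a smallest closed interval $J(u)$, its \emph{window}. The window is a finitary function of $M$, and it lies between two consecutive cuts. If $u'\in J(u)$, then $J(u')\subset J(u)$. If $u$ is unmarked, then $J(u)=\{u\}$.

An \emph{item} is the set of all blocks with a given window. Order the items by the right endpoints of their windows, and break ties by putting the shorter window first. Let $\prec$ order the blocks according to their items, and from left to right within an item. For an item $Q$, put $\xi_{\min Q}=V|_Q$, and let $\xi$ be blank at the other blocks of $Q$. Then $(E,\xi)\cong_E(E,V)$. We shall apply Proposition \ref{prop:crit} to $\xi$. At a blank site we take $A_t(n)=\emptyset$ and $\mu_{t,n}=\mu_t$, which is a point mass.

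Fix an item $Q$ with window $[a,b]$, and let $t=\min Q$. Call a block \emph{exposed} if it belongs to an earlier item. The window of an exposed block consists of exposed blocks and lies in $(-\infty,b]$. All blocks of $[a,b]\setminus Q$ are exposed. Call a block $u<a$ \emph{pending} if it is not exposed. The window of a pending block contains $b$. So pending blocks are marked and lie between the last cut $c\le a$ and $a$, and there are finitely many of them.

Let $\Phi$ be the set of exposed marked blocks. For $y\ge0$, let $m_y$ be the largest $m\le a$ for which $[m,a)$ has $\Phi$-score $y$. These numbers exist, because the $\Phi$-score is at least the $M$-score and grows by at most $1$ with each block. They are finitary functions of $M$, and $a=m_0>m_1>\cdots$. The \emph{segment} $T_y=[m_y,m_{y-1})$ has $\Phi$-score $1$, and its first block is not in $\Phi$.

Every pending block $u$ is the first block of a segment. For this it suffices to check that $(u,m)$ has nonnegative $\Phi$-score for $u<m\le a$, which we do by induction on $m$. If $m-1\notin\Phi$, the inductive step is clear. If $m-1\in\Phi$, then $J(m-1)$ starts at some $m'>u$. The interval $[m',m)$ is an initial segment of a closed interval, so it has nonnegative score, and the inductive hypothesis applies to $(u,m')$.

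Let $A_t(n)$ consist of the first blocks of the earlier items which meet $[m_n,b]$. Let $\mu_{t,n}$ be the law of $V|_Q$ given $E$ and the exposed letters in $[m_n,b]$. The law of $V$ on an interval, given $E$, depends only on the restriction of $E$ to that interval. So $A_t(n)$ and $\mu_{t,n}$ are of the form required in Proposition \ref{prop:crit}.

\begin{lem}\label{lem:i}
Condition (i) of Proposition \ref{prop:crit} holds.
\end{lem}

\begin{proof}
We first write down the law of the letters. For an arbitrary sequence of letters, and a block $u\le b$ which descends a level $x$, define $\chi_{u,x}$ as follows. It is $1$ if no block in $(u,b]$ climbs $x$. Otherwise it is $k$ if the last climb of $x$ before $u$ and the first climb after $u$ record the same color, and $0$ if they do not. Let $\chi_u=\prod_x\chi_{u,x}$. Then $0\le\chi_u\le k^{\max(-D_u,0)}$, and $\chi_u=1$ if $u$ is good.

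Let $c\le a$ be any cut. By \eqref{eq:score}, $\hS_u\ge\hS_c$ for $u\ge c$. So in $[c,b]$ the climbs and descents of each level alternate, starting with a climb. The colors recorded by $r$ climbs of one level have probability $k^{-r}$ under $\nu$. Their true probability is $k^{-1}$ if they agree and $0$ otherwise. Consequently the law of $V|_{[c,b]}$ has density $\prod_{c\le u\le b}\chi_u$ with respect to $\nu$.

The factors are local in the following sense. Let $m\le u\le e\le b$.
\begin{quote}
$(*)$ If $\hS_m\le\hS_{u+1}$, and either $\hS_{e+1}\ge\hS_u$ or $e=b$, then $\chi_u$ is determined by the letters in $[m,e]$.
\end{quote}
By \eqref{eq:score}, this applies to $[m,e]=J(u)$ when $u$ is exposed or belongs to $Q$. Thus the factors of the exposed blocks depend only on exposed letters, and those of $Q$ only on the letters in $[a,b]$. It follows that
\begin{equation}\label{eq:mu}
\mu_t(\omega)\ \propto\ \Bigl(\prod_{u\in Q}\nu_u(\omega_u)\chi_u\Bigr)\,z(\omega),\qquad
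z(\omega)=\int\prod_{u\text{ pending}}\chi_u\,d\nu .
\end{equation}
Here $V|_Q=\omega$, the exposed letters are fixed, and the integral is over the pending letters. We will show that, up to a factor independent of $\omega$, the function $z$ hardly depends on the exposed letters to the left of $m_n$.

\smallskip
\emph{A renewal equation.} Put $\zeta_y=-\lambda$ if $m_y$ is pending and bad, and $\zeta_y=1$ otherwise. This is the score of $T_y$ once the pending bad blocks are added to $\Phi$. For $y\ge0$, consider the two conditions
\[
(\mathrm L_y)\quad\zeta_{y+1}+\dots+\zeta_i\ge0\ \text{ for all }i>y,\qquad
(\mathrm R_y)\quad\zeta_i+\dots+\zeta_y\ge0\ \text{ for all }1\le i\le y .
\]
Call $y$ a \emph{break} if both hold. All large $y$ are breaks.

If $(\mathrm L_y)$ holds, then by \eqref{eq:score} and $(*)$ the factors $\chi_u$ of the pending blocks $u<m_y$ are determined by the letters to the left of $m_y$. If $(\mathrm R_y)$ holds, then the factors of the pending blocks $u\ge m_y$ are determined by the letters in $[m_y,b]$. Here we use that $T_i\setminus\{m_i\}$ has score $0$. Define
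\[
z_y=\int\mathbf 1\{(\mathrm L_y)\}\prod_{u<m_y\text{ pending}}\chi_u\,d\nu ,
\]
which does not depend on $\omega$ and equals $1$ for large $y$.

The event that $y$ is the smallest break is the intersection of $(\mathrm L_y)$ with an event which depends only on $\zeta_1,\dots,\zeta_y$. Decomposing according to the smallest break therefore gives the first equation below. The second is obtained in the same way, from the smallest break $y+j$ with $j\ge1$ of the truncated sequence $(\zeta_i)_{i>y}$:
\begin{equation}\label{eq:renewal}
z(\omega)=z_0+\sum_{y\ge1}f_y(\omega)z_y,\qquad z_y=\sum_{j\ge1}f_{y,j}\,z_{y+j}.
\end{equation}
The coefficients are nonnegative. The coefficient $f_y(\omega)$ involves only $\omega$ and the exposed letters in $[m_y,b]$, and $f_{y,j}$ involves only the exposed letters in $[m_{y+j},m_y)$. Also $f_{y,1}=\nu(\zeta_{y+1}=1)\ge1-\beta$.

To bound the other coefficients, suppose that $y\ge1$ is the smallest break, and that $r$ of the numbers $\zeta_1,\dots,\zeta_y$ equal $-\lambda$. Each of the positions $0,\dots,y-1$ is adjacent, on its left or on its right, to a run of consecutive segments of negative total score. Since $(\mathrm L_y)$ holds, the run can be taken within $T_1,\dots,T_y$. Such a run is shorter than $\lambda+1$ times the number of its entries $-\lambda$. Choosing disjoint runs greedily, for each side separately, we get $y\le2(\lambda+1)r$.

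The same count applies to the $j-1$ inner positions of a configuration which contributes to $f_{y,j}$. For $j\ge2$ it gives $j\le4(\lambda+1)r$. Summing over the possible sets of bad blocks and using \eqref{eq:small}, we conclude that
\begin{equation}\label{eq:coeff}
f_y(\omega)\le2^y\gamma^{y/(4\lambda+4)}=\beta^y\quad(y\ge1),\qquad f_{y,j}\le\beta^j\quad(j\ge2).
\end{equation}

\smallskip
\emph{Loss of memory.} Since $z_y\ge(1-\beta)z_{y+1}$, the ratios $\rho_y=z_{y+1}/z_y$ lie in $(0,2]$. Write $\Pi_{y,j}=\rho_y\cdots\rho_{y+j-1}$. Then \eqref{eq:renewal} becomes
\begin{equation}\label{eq:ratio}
\frac1{\rho_y}=f_{y,1}+\sum_{j\ge2}f_{y,j}\Pi_{y+1,j-1},\qquad
\frac{z(\omega)}{z_0}=1+\sum_{y\ge1}f_y(\omega)\Pi_{0,y}.
\end{equation}
Take two possible configurations of the exposed letters which agree on $[m_n,b]$, and use primes for the second. We claim that
\[
|\rho_y-\rho'_y|\le2^{y-n+1}\qquad(y\ge0).
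\]
This is trivial for $y\ge n$, and we proceed by downward induction. If the claim holds at the indices $i,\dots,i+j-1$, then $|\Pi_{i,j}-\Pi'_{i,j}|\le4^j2^{i-n}$.

Let $y<n$, and compare the $j$-th terms of the first equation in \eqref{eq:ratio} for the two configurations. The terms with $j=1$ agree. If $j\ge2$ and $y+j\le n$, then $f_{y,j}=f'_{y,j}$, and the terms differ by at most $(4\beta)^j2^{y-n}$. If $y+j>n$, both terms lie in $[0,(2\beta)^j]$, and the same bound holds. Therefore
\[
|\rho_y-\rho'_y|\le4\Bigl|\frac1{\rho_y}-\frac1{\rho'_y}\Bigr|\le4\cdot2^{y-n}\sum_{j\ge2}(4\beta)^j\le2^{y-n+1},
\]
which proves the claim. The same comparison in the second equation gives
\[
\Bigl|\frac{z(\omega)}{z_0}-\frac{z'(\omega)}{z'_0}\Bigr|\le2^{-n}\sum_{y\ge1}(4\beta)^y\le5\beta2^{-n}.
\]
Both ratios on the left are at least $1$, and the first factor in \eqref{eq:mu} is the same for the two configurations. Hence
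\[
\mu_t\ge(1+5\beta2^{-n})^{-2}\mu'_t\ge(1-\epsilon_n)\mu'_t .
\]
Since $\mu_{t,n}$ is an average of such laws $\mu'_t$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:ii}
Condition (ii) of Proposition \ref{prop:crit} holds.
\end{lem}

\begin{proof}
Every item lies between two consecutive cuts. The arrows from an item with window $[a,b]$ go to items which meet $[m_{L_t},b]$, so no arrow crosses a cut from left to right.

Call a cut $c$ \emph{safe} if, for every $t\ge c$, the number $L_t$ is at most the $M$-score of $[c,\min J(t))$. In that case $m_{L_t}\ge c$ for every item to the right of $c$, because $\Phi$-scores are at least $M$-scores. So no arrow crosses a safe cut in either direction.

Condition on $E$, and suppose that $0$ is a cut. The $M$-score $n_t$ of $[0,\min J(t))$ is nonnegative for $t\ge0$. The gaps between cuts near $t$ are $o(t)$, so $n_t/t\to1/2$ by the law of large numbers. Thus $0$ is safe with conditional probability $\prod_{t\ge0}(1-\epsilon_{n_t})>0$. Since $(E,L)$ is i.i.d., there are almost surely safe cuts on both sides of the origin. Every site which can be reached from $0$ lies between them.
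\end{proof}

\noindent\textbf{Proof of Proposition \ref{prop:block}}: By Lemmas \ref{lem:i} and \ref{lem:ii}, Proposition \ref{prop:crit} applies to $(E,\xi)$ and gives \eqref{eq:goal}. In particular $(\ell,V)$ is ergodic, so Theorem \ref{thm:MS} applies to the marks. Hence
\[
(\ell,V)\times B(2)\cong_\ell(E,V)\times B(2-h(M\mid\ell,V)),
\]
where $2-h(M\mid\ell,V)\ge1$. By \eqref{eq:goal}, and since $E=\ell\times M$ with $M$ i.i.d., the right-hand side is isomorphic, in the sense of $\cong_\ell$, to the product of $\ell$ and an i.i.d.\ process.\hfill$\square$

\section*{Open Problems}
\begin{enumerate}
\item Let $p\le kq$. Is $h_*$ the supremum of the entropies of the i.i.d.\ finitary factors of $Z$?
\item Let the colors be i.i.d.\ but not uniform. The proof of Theorem \ref{thm:neg} shows that $H(C_0)<\log(p/q)$ is necessary for $Z$ to be finitarily isomorphic to an i.i.d.\ process. Is it sufficient?
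\item What is the threshold for walks with drift on $\Z^d$, $d\ge2$?
\end{enumerate}

\end{document}
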